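\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\CC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The optimal growth of Sobolev norms\\ for the cubic Szeg\H{o} equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast Sobolev norms can grow for the cubic Szeg\H{o} equation $i\partial_tu=\Pi(|u|^2u)$ on the circle. Let $s>1/2$ and let $\omega\ge1$ be nondecreasing. There is an $H^s$ solution with $\|u(t)\|_{H^s}\ge e^{\omega(t)}$ for all large $t$ if and only if
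\[
\int_1^\infty\omega(t)^{2s+1}\,\frac{dt}{t^2}<\infty .
\]
Every $H^s$ solution satisfies $\|u(t)\|_{H^s}\le\exp o(|t|^{1/(2s+1)})$, and this bound cannot be improved. In particular the exponential bound of G\'erard and Grellier, which was expected to be optimal, is never attained. Smooth solutions grow at most like $\exp(|t|^{o(1)})$, and every such rate is exceeded, at all large times, by a dense set of smooth solutions.
\end{abstract}

\section{Introduction}

Let $\T$ be the unit circle, $\Pi$ the projection onto nonnegative Fourier modes, $H^s_+=\Pi H^s(\T)$ and $C^\infty_+=\bigcap_sH^s_+$. The cubic Szeg\H{o} equation
\begin{equation}\label{szego}
i\partial_tu=\Pi(|u|^2u),\qquad u(0)=u_0,
\end{equation}
was introduced by G\'erard and Grellier \cite{GG10} as a model of Hamiltonian evolution without dispersion. It is globally well posed in $H^s_+$ for $s\ge1/2$ and conserves the $H^{1/2}$ norm. The growth of higher norms measures the transfer of energy to high frequencies.

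\subsection*{Previous results}

For $s>1$, G\'erard and Grellier \cite{GG10} proved that $\|u(t)\|_{H^s}\le Ce^{C|t|}$. In \cite{GG17} they proved that, for a dense $G_\delta$ set of data in $C^\infty_+$, the norms with $s>1/2$ grow faster than every power of $t$ along some sequence of times. Along another sequence these solutions return to their data. To my knowledge these are the best known upper and lower bounds, and no solution on the circle with $\|u(t)\|_{H^s}\to\infty$ was known.

According to \cite[Remark 1]{GG17}, ``the exponential rate is expected to be optimal but the question remains open''. The question is raised again in \cite{Th,BE}. Exponential growth has been found for several neighbouring equations: by Xu \cite{Xu} for a linear perturbation of \eqref{szego}, by Thirouin \cite{Th} for a quadratic Szeg\H{o} equation, where it matches the upper bound, and recently by Chen \cite{Ch} for the half-wave equation on the circle. For \eqref{szego} on the real line, Pocovnicu \cite{Po} found solutions growing like $|t|^{2s-1}$.

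\subsection*{New results}

We solve the problem for \eqref{szego} itself. A \emph{rate} is a nondecreasing function $\omega:[1,\infty)\to[1,\infty)$.

\begin{theorem}\label{main}
Let $s>1/2$.

\emph{(a)} For every $u_0\in H^s_+$, the function $F(t)=\sup_{|\tau|\le t}\log(2+\|u(\tau)\|_{H^s})$ satisfies
\[
\int_1^\infty F(t)^{2s+1}\,\frac{dt}{t^2}<\infty .
\]
In particular $F(t)=o(t^{1/(2s+1)})$ as $t\to\infty$.

\emph{(b)} Conversely, let $\omega$ be a rate with $\int_1^\infty\omega(t)^{2s+1}t^{-2}\,dt<\infty$. For a dense set of $u_0\in H^s_+$,
\begin{equation}\label{fast}
\lim_{t\to\pm\infty}\frac{\log\|u(t)\|_{H^r}}{\omega(|t|)}=+\infty
\end{equation}
for every $r\in(1/2,s]$.
\end{theorem}

For example, there is an $H^1$ solution with $\|u(t)\|_{H^1}\ge\exp(t^{1/3}(\log t)^{-\beta})$ for all large $t$ if and only if $\beta>1/3$.

\begin{theorem}\label{smooth}
If $u_0\in C^\infty_+$, then $\|u(t)\|_{H^s}\le C\exp(|t|^\delta)$ for all $s,\delta>0$, with $C=C(u_0,s,\delta)$. Conversely, let $\omega$ be a rate with $\omega(t)=O(t^\delta)$ for every $\delta>0$. For a dense set of $u_0\in C^\infty_+$, \eqref{fast} holds for every $r>1/2$.
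\end{theorem}

\begin{corollary}\label{cor}
Let $s>1/2$.

\emph{(a)} For each $\alpha\in(0,\frac1{2s+1})$ there is a dense set of $u_0\in H^s_+$ such that $\log\|u(t)\|_{H^r}\asymp|t|^\alpha$ as $|t|\to\infty$, for every $r\in(1/2,s]$.

\emph{(b)} Let $\omega$ be a rate with $\omega(t)=o(t^{1/(2s+1)})$. For a dense $G_\delta$ set of $u_0\in H^s_+$, we have $\limsup_{t\to+\infty}\omega(t)^{-1}\log\|u(t)\|_{H^r}=+\infty$ for every $r\in(1/2,s]$.
\end{corollary}

\subsection*{Outline}

The exponent has a simple explanation. The singular values of the Hankel operator $H_u$ are conserved, and $H^s$ regularity allows about $N$ of them to have size $\e=N^{-s}$. At amplitude $\e$, energy needs time $\e^{-2}$ to cross one dyadic frequency scale. Crossing $N$ scales takes time $N^{2s+1}$.

The upper bound is proved in Section \ref{sec:upper}. We use a weighted estimate of Combes--Thomas type \cite{CT} for $e^{i\tau H_u^2}$, with a weight that is constant across the few scales where a frequency envelope \cite{Tao} of $u$ is large. The identities behind the explicit formula of \cite{GG15} transfer this estimate to the solution.

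The lower bounds use the inverse spectral formula of \cite{GG17}. In Section \ref{sec:block} we design a block of $2N$ singular values of size $\e$. It lives at frequencies of order $N$ at time $0$, and its angles all align at time $2\pi N\e^{-2}$. The approach to alignment forces exponential concentration. This is related to the rapid decay of the singular values of positive Hankel matrices \cite{BT}. In Section \ref{sec:glue} we superpose infinitely many blocks with no loss of regularity, so that their periods of growth can cover all large times.

\section{Notation and quoted results}

We identify $L^2_+$ with the Hardy space of the disc and use normalized measure on $\T$. Let $J$ be the Fourier multiplier $1+n$, and put $\|v\|_{H^s}=\|J^sv\|_{L^2}$. For $j\ge0$, let $\Delta_j$ project onto the modes with $2^j\le n+1<2^{j+1}$. The shift, Toeplitz and Hankel operators on $L^2_+$ are
\[
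Sh=zh,\qquad T_bh=\Pi(bh),\qquad H_vh=\Pi(v\bar h).
\]
The operator $H_v$ is antilinear, with matrix $(\hat v(n+n'))_{n,n'\ge0}$, and $H_v^2$ is linear and nonnegative. The singular values of $H_v$ are $\mu_1(v)\ge\mu_2(v)\ge\cdots$. For $m\ge0$ put
\[
E_m(v)^2=\|S^{*m}H_v\|_\HS^2=\sum_{n\ge m}(n-m+1)|\hat v(n)|^2 .
\]
For $r>1/2$, direct summation gives
\begin{equation}\label{tails}
E_m(v)\le(1+m)^{\frac12-r}\|v\|_{H^r},\qquad
\|v\|_{H^r}^2\asymp\sum_{m\ge0}(1+m)^{2r-2}E_m(v)^2\asymp\|J^{r-\frac12}H_v\|_\HS^2 .
\end{equation}
We use the following published results.

\medskip\noindent\textbf{(F1) The flow and the Lax pair} \cite{GG10}. For $s>1/2$, equation \eqref{szego} defines a continuous global flow on $H^s_+$. It conserves the $L^2$ norm, and
\[
\frac{d}{dt}H_u^2=[-iT_{|u|^2},H_u^2].
\]
In particular the numbers $\mu_j(u(t))$ do not depend on $t$.

\medskip\noindent\textbf{(F2) Hankel operators} \cite[Chapters 4 and 6]{Pe}. Let $v\in H^{1/2}_+$. By the Adamyan--Arov--Krein theorem, for each $N\ge1$ there is $g$ with $\rank H_g<N$ and $\|H_{v-g}\|=\mu_N(v)$. By the theorem of Peller and Semmes, $\sum_j\mu_j(v)^p\asymp\|v\|_{B^{1/p}_{p,p}}^p$ for $0<p<\infty$. Since $B^{1/p}_{p,p}\subset B^{1/2}_{2,p}$ for $p\le2$, it follows that
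\begin{equation}\label{peller}
\sum_l\big(2^{l/2}\|\Delta_lv\|_{L^2}\big)^p\le C_p\sum_j\mu_j(v)^p,\qquad0<p\le2 .
\end{equation}

\medskip\noindent\textbf{(F3) The inverse spectral formula} \cite[Theorem 2]{GG17}. By \emph{spectral data} we mean a finite family of pairs $(a_j,b_j)\in\C^2$, $1\le j\le d$, such that $0<|b_j|<|a_j|$ and the intervals $[|b_j|,|a_j|]$ are disjoint. The order of the pairs is irrelevant. The matrix
\[
\CC(z)=\left(\frac{a_j-zb_k}{|a_j|^2-|b_k|^2}\right)_{1\le j,k\le d}
\]
is invertible for $|z|\le1$. Put
\[
U[a,b](z)=\one^T\CC(z)^{-1}\one,\qquad\one=(1,\dots,1)^T .
\]
The solution of \eqref{szego} with datum $U[a,b]$ is $U[a(t),b(t)]$, where
\begin{equation}\label{angles}
a_j(t)=a_je^{it|a_j|^2},\qquad b_j(t)=b_je^{it|b_j|^2}.
\end{equation}
In the notation of \cite{GG17}, $a_j=s_{2j-1}\overline{\Psi_{2j-1}}$ and $b_j=s_{2j}\Psi_{2j}$, with constant unimodular $\Psi_r$. The functions $U[a,b]$ with $d$ pairs form a dense open subset of the manifold $\{v:\rank H_v=d\}$ \cite{GG10,GG12}. These manifolds contain all nonzero polynomials, so the functions $U[a,b]$ are dense in $C^\infty_+$ and in every $H^s_+$.

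\medskip
We also use M.~Riesz's theorem for functions with values in a Hilbert space: $\Pi$ is bounded on $L^p$, $1<p<\infty$, with a norm independent of the dimension.

\section{The upper bound}\label{sec:upper}

\begin{proposition}\label{upper}
Let $s>1/2$ and $u_0\in H^s_+$. Let $1/2<\sigma_1\le\sigma_2$, and let $(\e_k)_{k\ge0}$ be positive numbers with
\[
\mu_{2^k}(u_0)\le\e_k,\qquad2^{-\sigma_2}\le\e_{k+1}/\e_k\le2^{-\sigma_1}.
\]
There is $C$, independent of $k$, such that $\|u(t)\|_{H^s}\le\exp(C2^k)$ for $|t|\le2^k\e_k^{-2}$.
\end{proposition}

\begin{proof}
We may assume $u_0\ne0$. Write $N=2^k$, $\e=\e_k$, $T=N\e^{-2}$ and $\mu_j=\mu_j(u_0)$. Constants are independent of $k$ and $t$. Note that $T\lesssim N^{1+2\sigma_2}$.

\smallskip\noindent\emph{Step 1: at each time only $O(N)$ scales are large.}
For $v\in H^{1/2}_+$ put
\[
\alpha_l(v)=2^{l/2}\|\Delta_lv\|_{L^2},\qquad\beta_l(v)=\sup_m2^{-|l-m|/8}\alpha_m(v).
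\]
Then $\beta_j\le2^{|j-l|/8}\beta_l$, and $\sum\beta_l^p\le C_p\sum\alpha_l^p$ for every $p>0$.

Let $v=u(t)$, for any $t$. By (F1) and (F2), $v=g+h$ with $\rank H_g<N$ and $\|H_h\|\le\e$. Thus $\mu_j(g)\le\mu_j+\e$ and $\mu_{j+N}(h)\le\mu_j$. Fix $0<p<1/\sigma_2$. Summing over dyadic ranges of $j$,
\[
\sum_j\mu_j(g)^p\lesssim\e^p\sum_{l<k}2^l2^{p\sigma_2(k-l)}\lesssim N\e^p,\qquad
\sum_j\mu_j(h)^2\le2N\e^2+\e^2\sum_{l\ge k}2^l2^{-2\sigma_1(l-k)}\lesssim N\e^2 .
\]
Since $\beta_l(v)\le\beta_l(g)+\beta_l(h)$, \eqref{peller} and Chebyshev's inequality give
\begin{equation}\label{few}
\#\{l:\beta_l(v)>\e\}\le CN .
\end{equation}

\noindent\emph{Step 2: a weighted estimate.}
Let $m=\max(j,l)$. The matrix of $\Delta_jH_v\Delta_l$ involves only coefficients $\hat v(n)$ with $2^m\le n+1<2^{m+2}$, each at most $2^{\min(j,l)}$ times. Estimating its Hilbert--Schmidt norm gives
\[
\|\Delta_jH_v\Delta_l\|\le2^{-|j-l|/2}(\alpha_m+\alpha_{m+1})\lesssim2^{-3|j-l|/8}\min(\beta_j,\beta_l).
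\]
Consequently
\[
\|\Delta_jH_v^2\Delta_l\|\lesssim(1+|j-l|)\,2^{-3|j-l|/8}\beta_j\beta_l .
\]
For a large integer $L$, define
\[
\varphi_j=\tfrac18\#\{0\le i<\min(j,L):\beta_i\le\e\},\qquad Z=\sum_j2^{\varphi_j}\Delta_j .
\]
We have $|\varphi_j-\varphi_l|\le|j-l|/8$. If $\varphi_j\ne\varphi_l$, then $\beta_i\le\e$ for some $i$ between $j$ and $l$, and so $\beta_j\beta_l\le2^{|j-l|/8}\e^2$. Therefore, for all $j,l$,
\[
\|\Delta_j(ZH_v^2Z^{-1}-H_v^2)\Delta_l\|=|2^{\varphi_j-\varphi_l}-1|\,\|\Delta_jH_v^2\Delta_l\|\lesssim\e^2(1+|j-l|)\,2^{-|j-l|/8}.
\]
By Schur's test, $ZH_v^2Z^{-1}$ is within $C\e^2$ of a self-adjoint operator. Since $Z1=1$, we get $\|Ze^{i\tau H_v^2}1\|_{L^2}\le e^{C\e^2|\tau|}$. By \eqref{few}, $\varphi_j\ge j/8-CN$ for $j\le L$. Letting $L\to\infty$ yields
\begin{equation}\label{CT}
\|e^{i\tau H_{u(t)}^2}1\|_{H^{1/8}}\le e^{CN}\qquad(t\in\mathbb R,\ |\tau|\le T).
\end{equation}

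\noindent\emph{Step 3: a bound slightly above $H^{1/2}$.}
Let $W(t)$ be the unitary solution of $W'=-iT_{|u|^2}W$, $W(0)=I$. By (F1), $H_{u(t)}^2=W(t)H_{u_0}^2W(t)^*$. Since $T_{|u|^2}1=H_u^21$, we have $(W^*1)'=iH_{u_0}^2W^*1$. Hence $W(t)^*1=e^{itH_{u_0}^2}1$, and
\begin{equation}\label{Wone}
W(t)W(\tau)^*1=W(t)e^{i(\tau-t)H_{u_0}^2}W(t)^*1=e^{i(\tau-t)H_{u(t)}^2}1 .
\end{equation}
Next, $[T_{|u|^2},S]f=(|u|^2Sf\,|\,1)1=(Sf\,|\,H_u^21)1$. Integrate the identity $(W^*SW)'=iW^*[T_{|u|^2},S]W$ and use \eqref{Wone} to obtain
\[
SW(t)f-W(t)Sf=i\int_0^t\big(SW(\tau)f\,\big|\,H_{u(\tau)}^21\big)\,e^{i(\tau-t)H_{u(t)}^2}1\,d\tau .
\]
The scalar product is bounded by $\mu_1^2\|f\|_{L^2}$. Let $|t|\le T$ and $W=W(t)$. By \eqref{CT} and \eqref{Wone},
\[
\|W1\|_{H^{1/8}}\le e^{CN},\qquad\|WS-SW\|_{L^2\to H^{1/8}}\le e^{CN}.
\]
Now $Wz^n=S^nW1+\sum_{j<n}S^{n-1-j}(WS-SW)z^j$, and $S^j$ has norm at most $(1+j)^{1/8}$ on $H^{1/8}_+$. Thus $\|Wz^n\|_{H^{1/8}}\le(1+n)^2e^{CN}$, and $\|W\|_{H^3\to H^{1/8}}\le e^{CN}$.

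Fix $\theta\in(0,1)$ with $3\theta\le s-1/2$. Interpolation with the unitarity of $W$ gives $\|W\|_{H^{3\theta}\to H^{\theta/8}}\le e^{CN}$. By \eqref{tails},
\begin{equation}\label{slightly}
\|u(t)\|_{H^{1/2+\theta/8}}\asymp\|J^{\theta/8}H_{u(t)}\|_\HS=\|J^{\theta/8}WH_{u_0}\|_\HS\le e^{CN}\|J^{3\theta}H_{u_0}\|_\HS\lesssim e^{CN}.
\end{equation}

\noindent\emph{Step 4: the $H^s$ norm.}
Write $u_n=\hat u(t,n)$, $\langle n\rangle=1+n$ and $\gamma=\theta/16$. Symmetrization gives
\[
\frac d{dt}\|u\|_{H^s}^2=\frac12\im\sum_{n_1+n_3=n_2+n_4}\big(\langle n_2\rangle^{2s}+\langle n_4\rangle^{2s}-\langle n_1\rangle^{2s}-\langle n_3\rangle^{2s}\big)u_{n_1}\bar u_{n_2}u_{n_3}\bar u_{n_4}.
\]
When estimating absolute values we may assume $n_1\ge n_2\ge n_4\ge n_3\ge0$. Then $n_1-n_2\le n_4$ and $n_1\le2n_2$. The modulus of the multiplier is therefore
\[
\lesssim\langle n_1\rangle^{2s-1}\langle n_4\rangle\lesssim\langle n_1\rangle^{s-\gamma/2}\langle n_2\rangle^{s-\gamma/2}\langle n_4\rangle^\gamma .
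\]
By Cauchy--Schwarz, \eqref{slightly} and interpolation with the conserved $L^2$ norm,
\[
\Big|\frac d{dt}\|u\|_{H^s}^2\Big|\lesssim\|u\|_{H^{1/2+2\gamma}}^2\|u\|_{H^{s-\gamma/2}}^2\le e^{CN}\|u\|_{H^s}^{2-\gamma/s}\qquad(|t|\le T).
\]
So the derivative of $\|u\|_{H^s}^{\gamma/s}$ is bounded by $e^{CN}$ on $[-T,T]$. Integration finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $u_0\ne0$. Removing the first $m$ rows of $H_{u_0}$ is a perturbation of rank at most $m$, so $\sum_{j>m}\mu_j^2\le E_m(u_0)^2$. By \eqref{tails}, $\sum_jj^{2s-1}\mu_j^2<\infty$. Thus $(2^{ls}\mu_{2^l})_l\in\ell^2$. Fix $0<\delta<s-1/2$ and put
\[
\eta_k=\sum_l2^{-\delta|k-l|}2^{ls}\mu_{2^l},\qquad\e_k=2^{-ks}\eta_k,\qquad t_k=2^k\e_k^{-2}.
\]
Then $(\eta_k)\in\ell^2$, and $t_k$ increases to infinity. Proposition \ref{upper} applies with $\sigma_1=s-\delta$ and $\sigma_2=s+\delta$, and gives $F(t_k)\lesssim2^k$. Hence
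\[
\int_{t_0}^\infty F(t)^{2s+1}\frac{dt}{t^2}\le\sum_k\frac{F(t_{k+1})^{2s+1}}{t_k}\lesssim\sum_k\eta_k^2<\infty .
\]
Finally, $F(t)^{2s+1}/t\le\int_t^\infty F(\tau)^{2s+1}\tau^{-2}\,d\tau\to0$.
\end{proof}

\section{A matrix model}\label{sec:model}

We rewrite (F3) in a form that displays a contraction, as in \cite{GG15,GG17}. Fix spectral data, and put $x_j=|a_j|^2$, $y_j=|b_j|^2$ and $U=U[a,b]$. Define $w_k>0$ and $\tau_j>0$ by
\begin{equation}\label{weights}
w_k^2=(x_k-y_k)\prod_{j\ne k}\frac{x_j-y_k}{y_j-y_k},\qquad\tau_j^{-2}=\sum_k\frac{w_k^2}{(x_j-y_k)^2}.
\end{equation}
The partial fraction expansion $\prod_j\frac{x_j-\lambda}{y_j-\lambda}=1+\sum_k\frac{w_k^2}{y_k-\lambda}$ shows that $\sum_k\frac{w_k^2}{x_j-y_k}=1$. Hence the $j$-th row of
\[
O=\Big(\frac{\tau_jw_k}{x_j-y_k}\Big)_{j,k}
\]
is a unit eigenvector of $\diag(y)+ww^T$ with eigenvalue $x_j$. So $O$ is orthogonal, and $Ow=\tau$. Put
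\[
A=O^T\diag(a)\,O,\qquad B=\diag(b),\qquad M(z)=A-zB .
\]
The matrices $A$ and $B$ are normal and symmetric, and
\begin{equation}\label{model}
A^*A-B^*B=ww^T,\qquad OM(z)=\diag(\tau)\,\CC(z)\diag(w),\qquad U(z)=w^TM(z)^{-1}w .
\end{equation}

An approximate null vector of $\CC(1)$ forces $U$ to have energy at high frequencies.

\begin{lemma}\label{quasi}
Let $\xi\in\C^d\setminus\{0\}$ be supported on indices $k$ with $|b_k|\ge\e$. For every $m\ge0$,
\[
E_m(U)\ge\e-m\|U\|_{L^2}^2\,\frac{\|\CC(1)\xi\|_\infty}{\|\xi\|_\infty}.
\]
\end{lemma}

\begin{proof}
Let $\Sigma=BA^{-1}$. By \eqref{model},
\[
\hat U(n)=w^TA^{-1}\Sigma^nw,\qquad\|f\|^2-\|\Sigma f\|^2=|w^TA^{-1}f|^2 .
\]
Thus $\Sigma$ is a contraction. Also $\Sigma^n\to0$, because $M(z)$ is invertible for $|z|\le1$. Telescoping gives $\|\Sigma^mw\|^2=\sum_{n\ge m}|\hat U(n)|^2$, and in particular $\|\tau\|=\|w\|=\|U\|_{L^2}$. Since $AA^*-BB^*=ww^T$, we also have
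\[
\|\Sigma^mA\|_\HS^2-\|\Sigma^{m+1}A\|_\HS^2=\|\Sigma^mw\|^2 .
\]
Telescoping again gives $E_m(U)=\|\Sigma^mA\|_\HS$. Take $g_k=\xi_k/w_k$. Then $\|Ag\|\ge\|Bg\|\ge\e\|g\|$, and so
\[
E_m(U)\|g\|\ge\|\Sigma^mAg\|\ge\|Ag\|-m\|(I-\Sigma)Ag\|\ge\e\|g\|-m\|M(1)g\| .
\]
It remains to note that $\|M(1)g\|\le\|\tau\|\,\|\CC(1)\xi\|_\infty$ and $\|g\|\ge\|\xi\|_\infty/\|w\|$.
\end{proof}

\section{The building block}\label{sec:block}

Fix an integer $q\ge2$ and put $\kappa=1/(8q)$. In this section and the next, constants depend only on $q$ unless otherwise indicated. For $N\ge1$ and $1\le j\le N$, we now set
\[
x_j=1+\frac jN,\qquad y_j=\Big(1-\frac\kappa N\Big)x_j,\qquad\omega_j=e^{2\pi i\kappa x_j}.
\]
Then $1<y_1<x_1<\dots<y_N<x_N=2$. The \emph{block} $(N,\e,\pm)$ consists of the $N$ pairs
\[
a_j=\e\sqrt{x_j},\qquad b_j=\e\sqrt{y_j}\,\omega_j^{\pm1}.
\]
Its key arithmetic property is
\begin{equation}\label{arith}
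e^{-2\pi iNx_j}=1,\qquad e^{-2\pi iNy_j}=\omega_j .
\end{equation}

\subsection{Exponential concentration}

\begin{lemma}\label{conc}
Suppose that the spectral data $(a,b)$ contain the block $(N,\e,\pm)$, and that $|a_j|\notin(\e/2,2\e)$ for all other pairs. Let $u$ be the solution with $u(0)=U[a,b]$. For $0\le\pm t\le2\pi N\e^{-2}$ and $m\ge0$,
\begin{equation}\label{concineq}
E_m(u(t))\ge\e-Cm\|u(0)\|_{L^2}^2\,N^2\e^{-1}e^{-\e^2|t|/(8\pi)}.
\end{equation}
\end{lemma}

\begin{proof}
Conjugating the spectral data conjugates the Fourier coefficients and reverses time. So we may take the sign $+$. Write $\e^2t=2\pi N\vartheta$ with $0\le\vartheta\le1$. By \eqref{angles} and \eqref{arith}, the pairs of the block at time $t$ are
\[
\big(\e\phi(x_j),\,\e\phi(y_j)\big),\qquad\phi(y)=\sqrt y\,e^{-2\pi iN(1-\vartheta)y}.
\]
Let $y(\zeta)=(1-\kappa/N)(1+\zeta/N)$. At time $t$, the entry of $\CC(1)$ in an arbitrary row $j$ and in the $k$-th column of the block is $f_j(k)$, where
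\[
f_j(\zeta)=\frac{a_j(t)-\e\phi(y(\zeta))}{|a_j|^2-\e^2y(\zeta)} .
\]
Put $\zeta_0=(N+1)/2$, and let $\mathcal Q$ be the square of points $\zeta=\zeta_0+\alpha+i\beta$ with $|\alpha|,|\beta|\le N/2$. On $\mathcal Q$ we have $1\le\re y\le5/2$ and $|\im y|\le1/2$. Each $f_j$ is holomorphic near $\mathcal Q$, and on $\mathcal Q$
\[
|f_j(\zeta)|\le CN\e^{-1}e^{2\pi(1-\vartheta)\max(\beta,0)}.
\]
Indeed, for a row outside the block the denominator has modulus $\gtrsim\max(|a_j|,\e)^2$. For a row in the block, $\e f_j(\zeta)$ is the mean of $\phi'$ on the segment from $x_j$ to $y(\zeta)$.

Define
\[
\Gamma(\zeta)=\exp\big(i\pi(1-\vartheta)\zeta-\vartheta(\zeta-\zeta_0)^2/N\big).
\]
Let $\xi_k=(-1)^k\Gamma(k)$ on the block, and $\xi_k=0$ elsewhere. Then $\|\xi\|_\infty\ge e^{-1/4}$. By the residue theorem,
\[
(\CC(1)\xi)_j=\frac1{2i}\int_{\partial\mathcal Q}\frac{f_j(\zeta)\Gamma(\zeta)}{\sin\pi\zeta}\,d\zeta .
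\]
On $\partial\mathcal Q$ we have $|\sin\pi\zeta|\ge e^{\pi|\beta|}/4$. The integrand is therefore bounded by
\[
CN\e^{-1}\exp\big(-\pi\vartheta|\beta|+\vartheta(\beta^2-\alpha^2)/N\big)\le CN\e^{-1}e^{-\vartheta N/4}.
\]
Since $\vartheta N/4=\e^2t/(8\pi)$, Lemma \ref{quasi} gives the result.
\end{proof}

\subsection{Regularity at time zero}

Consider the block $(N,1,+)$ alone, with the matrices $\CC(z)$ and $M(z)$ of Section \ref{sec:model}. For $z\in\T$ put
\[
\Lambda(z)=\|M(z)^{-1}\| .
\]
Since $\|M(z)\|\le2\sqrt2$, we have $\Lambda\ge1/3$. We first record three facts.

First, $\|w\|^2=\sum(x_j-y_j)\le1$. Each factor of the product in \eqref{weights} equals
\[
1+\frac{\kappa x_j}{(1-\kappa/N)(j-k)}=1+\frac{\kappa x_k}{j-k}+O(1/N)
\]
and lies in $[1/2,3/2]$. Taking logarithms and summing gives
\begin{equation}\label{wsize}
Nw_k^2\asymp\Big(\frac{N+1-k}k\Big)^{\kappa x_k},\qquad\text{and hence}\qquad\sum_k(Nw_k^2)^{\pm3q}\lesssim N,
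\end{equation}
because $3q\kappa x_k\le3/4$.

Second, $A=(Y+ww^T)^{1/2}$, where $Y=\diag(y)$. Write
\[
M(z)=G+D,\qquad G=A-Y^{1/2},\qquad D=\diag(D_k),\quad D_k=\sqrt{y_k}\,(1-z\omega_k).
\]
The formula $\sqrt x=\frac2\pi\int_0^\infty\frac x{x+\lambda^2}\,d\lambda$ and the rank-one resolvent identity give
\begin{equation}\label{kernel}
G_{jk}=w_jw_k\,\mathsf g(y_j,y_k),\qquad
\mathsf g(y,y')=\frac2\pi\int_0^\infty\frac{\lambda^2\,d\lambda}{(y+\lambda^2)(y'+\lambda^2)\big(1+w^T(Y+\lambda^2)^{-1}w\big)} .
\end{equation}
Thus $G$ is real and nonnegative, and $\|G\|\lesssim1$. On $[1,2]^2$ we have $\mathsf g\asymp1$ and $|\nabla\mathsf g|\lesssim1$.

Third, $\re D_k\ge0$ for $z\in\T$. So, with $M=M(z)$,
\begin{equation}\label{passive}
\|G^{1/2}f\|^2\le\re(Mf\,|\,f)\qquad(f\in\C^N).
\end{equation}
Together with $M^T=M$, this implies
\begin{equation}\label{passive2}
\|G^{1/2}M^{-1}G^{1/2}\|\le1,\qquad\|M^{-1}G^{1/2}\|=\|G^{1/2}M^{-1}\|\le\Lambda(z)^{1/2}.
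\end{equation}

\begin{lemma}\label{resolvent}
We have $\|\Lambda\|_{L^q(\T)}\lesssim N$ and $\|\Lambda\|_{L^\infty(\T)}\lesssim N^2$.
\end{lemma}

\begin{proof}
Let $N'=N/\kappa$. Then $\omega_k=e^{2\pi i(N+k)/N'}$, and this formula defines $\omega_k$ for all $k\in\Z/N'\Z$. Divide $\T$ into $N'$ equal arcs $I_k$ centred at $\bar\omega_k$. Write $|k-m|$ for the cyclic distance. Let $\gamma_k$ be the $k$-th column of $G^{1/2}$ for $1\le k\le N$, and let $\gamma_k=0$ for the other $k$. Put
\[
h_k=N\|\gamma_k\|^2,\qquad h_m^*=\sum_k\frac{h_k}{(1+|k-m|)^2}.
\]
By \eqref{kernel}, $h_k\asymp Nw_k^2$ for $1\le k\le N$.

Let $z\in I_m$, and let $M(z)f=g$. Put $\Phi=G^{1/2}f=\sum f_k\gamma_k$. By \eqref{passive}, $\|\Phi\|^2\le\|f\|\|g\|$. For $1\le k\le N$ with $k\ne m$,
\[
f_k=\frac{g_k-\gamma_k^T\Phi}{D_k},\qquad|D_k|\gtrsim\frac{|k-m|}N .
\]
In particular $\sum_{k\ne m}\|\gamma_k\|^2|D_k|^{-2}\lesssim Nh_m^*$, and
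\[
\Big(\sum_{k\ne m}|f_k|^2\Big)^{1/2}\lesssim N\|g\|+(Nh_m^*)^{1/2}\|\Phi\| .
\]
If $1\le m\le N$, we recover the remaining coordinate from
\[
f_m\gamma_m=\Phi+Q(z)\Phi-\sum_{k\ne m}\frac{g_k\gamma_k}{D_k},\qquad Q(z)=\sum_{k\ne m}\frac{\gamma_k\gamma_k^T}{D_k}.
\]
This gives $|f_m|\lesssim(N/h_m)^{1/2}\big((1+\|Q(z)\|)\|\Phi\|+(Nh_m^*)^{1/2}\|g\|\big)$. Insert $\|\Phi\|\le(\|f\|\|g\|)^{1/2}$ and absorb $\|f\|$. We obtain
\begin{equation}\label{pointwise}
N^{-1}\Lambda(z)\lesssim1+h_m^*+h_m^{-1}(1+\|Q(z)\|)^2\qquad(z\in I_m),
\end{equation}
where the last term is omitted unless $1\le m\le N$.

To estimate $Q$, let $\Xi$ be the matrix-valued step function equal to $N'y_k^{-1/2}\gamma_k\gamma_k^T$ on $I_k$ for $1\le k\le N$, and to $0$ elsewhere. Then $\|\Xi\|_\HS\lesssim h_k$ on $I_k$. With $\varrho=1-1/N'$, the matrix $(\Pi\Xi)(\varrho z)$ is the integral of $\Xi(\zeta)(1-\varrho z\bar\zeta)^{-1}$ over $\zeta\in\T$. Let $z\in I_m$ and $\zeta\in I_k$. The kernel is $O(N)$ if $k=m$, and otherwise
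\[
\Big|\frac1{1-\varrho z\bar\zeta}-\frac1{1-z\omega_k}\Big|\lesssim\frac N{|k-m|^2}.
\]
Hence $\|Q(z)-(\Pi\Xi)(\varrho z)\|_\HS\lesssim h_m^*$.

Regard $h$, $h^*$ and $h^{-1}$ as step functions on $\T$, the last one restricted to $I_1\cup\dots\cup I_N$. By \eqref{wsize} and Young's inequality, their $L^{3q}$ norms are $O(1)$. By M.~Riesz's theorem, applied with the Hilbert--Schmidt norm, the same holds for $\|Q\|$. H\"older's inequality in \eqref{pointwise} proves the first bound.

Finally, $1/\Lambda(z)$ is the smallest singular value of $M(z)$, so it is $\sqrt2$-Lipschitz in $z$. Therefore $\Lambda\ge\frac12\max\Lambda$ on an arc of length $\gtrsim1/\max\Lambda$. It follows that $\max\Lambda\lesssim\|\Lambda\|_{L^2}^2\lesssim N^2$.
\end{proof}

Although the inverse matrix is large, it is uniformly bounded when tested on smooth vectors. All $C^k$ norms below are taken on $[1,2]$.

\begin{lemma}\label{transfer}
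Let $z\in\T$ and $\zeta\in\C$ with $|\zeta-z|\le1/(4\Lambda(z))$. Then $\CC(\zeta)$ is invertible, and
\[
\Big|\sum_{j,k}\psi(y_k)\,(\CC(\zeta)^{-1})_{kj}\,\chi(x_j)\Big|\lesssim\|\psi\|_{C^2}\|\chi\|_{C^2}.
\]
\end{lemma}

\begin{proof}
Assume $\|\psi\|_{C^2}=\|\chi\|_{C^2}=1$. Write $M=M(z)$, $\Lambda=\Lambda(z)$ and $M(\zeta)=M-P$. Then $\|P\|\le1/(2\Lambda)$, so $M(\zeta)$ and $\CC(\zeta)$ are invertible, and
\begin{equation}\label{neumann}
M(\zeta)^{-1}=M^{-1}+M^{-1}P(I-M^{-1}P)^{-1}M^{-1}.
\end{equation}
Put $p_\psi=(w_k\psi(y_k))_k$. The identity $O^T\tau=w$ says that $\sum_j\tau_j^2/(x_j-y_k)=1$. With \eqref{model}, it shows that the sum to be estimated equals $p_\psi^TM(\zeta)^{-1}p_{\tilde\chi}$, where
\[
\tilde\chi(y)=\chi(y)+\sum_j\tau_j^2\,\frac{\chi(x_j)-\chi(y)}{x_j-y},\qquad\|\tilde\chi\|_{C^1}\lesssim1 .
\]
We claim that if $\|\psi\|_{C^1}\lesssim1$, then
\begin{equation}\label{split}
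p_\psi=G^{1/2}\xi+M\eta\qquad\text{with }\|\xi\|+\|\eta\|\lesssim1 .
\end{equation}
Let $m\in\{1,\dots,N\}$ minimize $|1-z\omega_m|$. Then $|D_k|\ge\frac12|\omega_k-\omega_m|\gtrsim|y_k-y_m|$. Let $\mathbf e_m$ be the $m$-th basis vector, and put
\[
f=\frac{\psi(y_m)}{w_m\,\mathsf g(y_m,y_m)}\,\mathbf e_m .
\]
By \eqref{kernel}, $\|G^{1/2}f\|\lesssim1$, and the $k$-th entry of $p_\psi-Gf$ is $O(w_k|y_k-y_m|)$. So $p_\psi-Gf=D\eta$ with $\|\eta\|\lesssim1$. Since $D=M-G$, this proves \eqref{split} with $\xi=G^{1/2}(f-\eta)$.

Apply \eqref{split} to both $\psi$ and $\tilde\chi$. By \eqref{passive2} and $M^T=M$,
\[
|p_\psi^TM^{-1}p_{\tilde\chi}|\lesssim1,\qquad\|M^{-1}p_\psi\|+\|M^{-1}p_{\tilde\chi}\|\lesssim\Lambda^{1/2}.
\]
The lemma now follows from \eqref{neumann}.
\end{proof}

The matrix of the block $(N,1,-)$ is $\overline{\CC(\bar\zeta)}$. Both lemmas therefore hold for it, with $\Lambda(\bar z)$ in place of $\Lambda(z)$. Passing from amplitude $1$ to amplitude $\e$ multiplies the matrix by $\e^{-1}$.

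\section{Superposing blocks}\label{sec:glue}

\begin{proposition}\label{glue}
There is $\nu\in(0,1/8]$, depending only on $q$, with the following property. Fix any spectral data, called the background, with associated function $U_0$. Let $(N_n,\e_n,\pm)_{n\ge1}$ be blocks with arbitrary signs and with $\e_{n+1}\le\nu\e_n$. Assume that $\e_1$ and $1/N_1$ are small enough, depending on the background. Let $U_n$ be the function associated with the background together with the first $n$ blocks, and put
\[
N_n^*=\sum_{l\le n}\nu^{l-n}N_l .
\]
Then $\|U_n-U_{n-1}\|_{L^\infty}\lesssim\e_n$, and for integers $k\ge1$
\begin{align}
\|U_n-U_{n-1}\|_{H^k}&\le C_k\,\e_n(N_n^*)^k&&\text{if }2k\le q,\label{sharp}\\
\|U_n-U_{n-1}\|_{H^k}&\le C_k\,\e_n(N_n^*)^{2k}&&\text{for all }k.\label{rough}
\end{align}
\end{proposition}

\begin{proof}
We eliminate the blocks one at a time. A direct estimate would lose a constant factor at each step. The exact identity \eqref{modulus} below and the Schwarz lemma remove this loss.

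\smallskip\noindent\emph{Step 1: Schur complements.}
For $\ba=(a,a')$ and $\bb=(b,b')$ in $\C^2$, which we equip with the maximum norm, let
\[
c(\ba,\bb)=\frac{a-\zeta b}{aa'-bb'} .
\]
The dependence on $\zeta$ is usually omitted from the notation. With the nodes $\ba_j=(a_j,\bar a_j)$ and $\bb_k=(b_k,\bar b_k)$, the matrix defining $U_n(\zeta)$ is $\CC_n=(c(\ba_j,\bb_k))_{j,k}$. Let $c(\ba,\cdot)$ and $c(\cdot,\bb)$ be the row and the column obtained by inserting the nodes of $\CC_n$. Define
\[
e_n(\ba,\bb)=c(\ba,\cdot)\,\CC_n^{-1}c(\cdot,\bb),\qquad
r_n(\ba)=1-c(\ba,\cdot)\,\CC_n^{-1}\one,\qquad
\ell_n(\bb)=1-\one^T\CC_n^{-1}c(\cdot,\bb).
\]
Put $\tilde c=c-e_{n-1}$. The Schur complement of $\CC_{n-1}$ in $\CC_n$ is the matrix $\mathcal S=(\tilde c(\ba_j,\bb_k))$, with $j,k$ in block $n$. Block inversion gives
\begin{equation}\label{recursion}
\begin{aligned}
U_n-U_{n-1}&=\ell_{n-1}(\cdot)\,\mathcal S^{-1}r_{n-1}(\cdot),&\qquad
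e_n-e_{n-1}&=\tilde c(\ba,\cdot)\,\mathcal S^{-1}\tilde c(\cdot,\bb),\\
r_n-r_{n-1}&=-\tilde c(\ba,\cdot)\,\mathcal S^{-1}r_{n-1}(\cdot),&
\ell_n-\ell_{n-1}&=-\ell_{n-1}(\cdot)\,\mathcal S^{-1}\tilde c(\cdot,\bb),
\end{aligned}
\end{equation}
where the dots now run over the nodes of block $n$.

\smallskip\noindent\emph{Step 2: an exact identity.}
Let $\rho_n=\prod|a_j|/|b_j|$, the product being over the pairs of $\CC_n$. Then
\[
\rho_n/\rho_{n-1}=(1-\kappa/N_n)^{-N_n/2}\in[1,2].
\]
We claim that
\begin{equation}\label{modulus}
|r_n(0)|=\rho_n,\qquad|\ell_n(0)|=\rho_n^{-1}\qquad\text{when }|\zeta|=1 .
\end{equation}
Indeed, $c(0,\bb_k)=\zeta/\bar b_k$ and $c(\ba_j,0)=1/\bar a_j$. For $|\zeta|=1$, direct computation gives
\[
(\CC_n)_{jk}-\frac\zeta{\bar b_k}=-\frac{\zeta a_j}{\bar b_k}\,\overline{(\CC_n)_{jk}},\qquad
(\CC_n)_{jk}-\frac1{\bar a_j}=-\frac{\zeta b_k}{\bar a_j}\,\overline{(\CC_n)_{jk}} .
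\]
The matrices on the left are rank-one perturbations of $\CC_n$, with determinants $r_n(0)\det\CC_n$ and $\ell_n(0)\det\CC_n$. Taking moduli of determinants proves \eqref{modulus}.

\smallskip\noindent\emph{Step 3: the induction.}
Fix $z\in\T$. Let $\Lambda_n$ be the function $\Lambda$ of the normalized block $(N_n,1,\pm)$, and define $\lambda_n=\lambda_n(z)$ by
\[
\lambda_n^{-1}=\sum_{l\le n}\nu^{l-n}\big(N_l+4\Lambda_l(z)\big).
\]
Thus $\lambda_n\le\min(1/N_n,\,1/(4\Lambda_n(z)))$ and $\lambda_{n+1}\le\nu\lambda_n$. Consider the polydiscs
\[
\Omega_n=\{|\zeta-z|<\lambda_n,\ |\ba|,|\bb|<2\e_n\},\qquad
\Omega_n'=\{|\zeta-z|<\lambda_n,\ |\ba|,|\bb|<\e_n/2\}.
\]
For a small $\delta\in(0,1)$ chosen below, we prove by induction that $\CC_{n-1}$ is invertible on $\Omega_n$ and that
\begin{equation}\label{ind}
\e_n|e_{n-1}|\le\delta,\qquad|r_{n-1}|\le2\rho_{n-1},\qquad|\ell_{n-1}|\le2\rho_{n-1}^{-1}\qquad\text{on }\Omega_n,
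\end{equation}
these three functions being holomorphic there. For $n=1$ this follows from (F3), \eqref{modulus} and continuity, uniformly in $z$, once $\e_1$ and $1/N_1$ are small enough.

Assume \eqref{ind}, and let $|\zeta-z|<\lambda_n$. The nodes of block $n$ are $\ba_j=\ba(x_j)$ and $\bb_k=\bb(y_k)$, where
\[
\ba(x)=\e_n(\sqrt x,\sqrt x),\qquad\bb(y)=\e_n\sqrt y\,\big(e^{\pm2\pi i\kappa'y},e^{\mp2\pi i\kappa'y}\big),\qquad\kappa'=\frac\kappa{1-\kappa/N_n}.
\]
On $[1,2]$ these curves have norm at most $\sqrt2\,\e_n$ and $C^2$ norm $O(\e_n)$. Cauchy's estimates and \eqref{ind} therefore give
\begin{equation}\label{cauchy}
\begin{gathered}
|\partial_x^i\partial_y^{i'}e_{n-1}(\ba(x),\bb(y))|\lesssim\delta\e_n^{-1}\qquad(0\le i,i'\le2),\\
\|r_{n-1}(\ba(\cdot))\|_{C^2}\lesssim\rho_{n-1},\qquad\|\ell_{n-1}(\bb(\cdot))\|_{C^2}\lesssim\rho_{n-1}^{-1}.
\end{gathered}
\end{equation}
Introduce two norms on $\C^{N_n}$:
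\[
|g|_\circ=\inf\{\|\chi\|_{C^2}:\chi(x_j)=g_j\text{ for all }j\},\qquad
|\xi|_*=\sup_{\|\psi\|_{C^2}\le1}\Big|\sum_k\psi(y_k)\xi_k\Big| .
\]
Write $\mathcal S=\mathcal B-\mathcal E$, where $\mathcal B$ is the matrix of block $n$ alone and $\mathcal E=(e_{n-1}(\ba_j,\bb_k))$. Lemma \ref{transfer} gives $|\mathcal B^{-1}g|_*\lesssim\e_n|g|_\circ$. The first line of \eqref{cauchy} gives $|\mathcal E\xi|_\circ\lesssim\delta\e_n^{-1}|\xi|_*$. Fix $\delta$, depending only on $q$, so that $\mathcal B^{-1}\mathcal E$ has norm at most $1/2$ for $|\cdot|_*$. Then $\mathcal S$ is invertible, hence so is $\CC_n$, and
\[
|\mathcal S^{-1}g|_*\lesssim\e_n|g|_\circ .
\]
If $|\ba|,|\bb|<\e_n/2$, the functions $y\mapsto\tilde c(\ba,\bb(y))$ and $x\mapsto\tilde c(\ba(x),\bb)$ have $C^2$ norms $O(\e_n^{-1})$. For the term $c$ this holds because its denominator has modulus at least $\frac34\e_n^2$. For $e_{n-1}$ it follows from Cauchy's estimates. Inserting these bounds in \eqref{recursion}, we find on $\Omega_n'$
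\begin{equation}\label{step}
|U_n-U_{n-1}|\le C_1\e_n,\qquad\e_n|e_n|\le C_1,\qquad|r_n|\le C_1\rho_n,\qquad|\ell_n|\le C_1\rho_n^{-1}.
\end{equation}
All these functions are holomorphic on $\Omega_n'$. The constant $C_1$ depends only on $q$, and not on $\nu$.

The polydisc $\Omega_{n+1}$ lies in the dilate of $\Omega_n'$ by the factor $4\nu$ about its centre $(z,0,0)$. By the Schwarz lemma and \eqref{modulus}, on $\Omega_{n+1}$ we have
\[
\e_{n+1}|e_n|\le\nu C_1,\qquad|r_n|\le(1+8\nu C_1)\rho_n,\qquad|\ell_n|\le(1+8\nu C_1)\rho_n^{-1}.
\]
Choose $\nu\le1/8$ with $\nu C_1\le\min(\delta,1/8)$. This closes the induction.

\smallskip\noindent\emph{Step 4: conclusion.}
By \eqref{step} and Cauchy's estimates,
\[
|(U_n-U_{n-1})^{(k)}(z)|\le k!\,C_1\e_n\lambda_n(z)^{-k}\qquad(z\in\T,\ k\ge0).
\]
Lemma \ref{resolvent} gives $\|\lambda_n^{-1}\|_{L^q}\lesssim N_n^*$ and $\|\lambda_n^{-1}\|_{L^\infty}\lesssim(N_n^*)^2$. All the stated bounds follow.
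\end{proof}

\section{Solutions with the fastest growth}

In the setting of Proposition \ref{glue}, give block $n$ the sign $(-1)^n$ and put
\[
T_n=2\pi N_n\e_n^{-2}.
\]
Suppose that $T_n$ increases to infinity and that $U_n\to u_0$ in $H^s$ for some $s>1/2$. Lemma \ref{conc} applies to block $n$ within the data of $U_{n'}$, for every $n'\ge n$. By continuity of the flow, \eqref{concineq} holds for the solution $u$ with datum $u_0$, for each block.

For every $t$ of large modulus there is an $n$ with
\begin{equation}\label{window}
T_{n-2}<(-1)^nt\le T_n .
\end{equation}
Take $m=\lfloor c_0\e_n^2N_n^{-2}e^{\e_n^2|t|/(8\pi)}\rfloor$, with $c_0>0$ small depending on $u_0$ and $q$. Then \eqref{concineq} gives $E_m(u(t))\ge\e_n/2$. By \eqref{tails}, for $1/2<r\le s$ and $t$ satisfying \eqref{window},
\begin{equation}\label{lower}
\log\|u(t)\|_{H^r}\ge\frac{r-1/2}{8\pi}\,\e_n^2T_{n-2}-C\log(N_n/\e_n),
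\end{equation}
with $C$ independent of $n$ and $t$.

It remains to choose the parameters. In each proof below we use only the blocks with $n\ge n_0$, where $n_0$ is large, and we keep their indices and signs.

\begin{proof}[Proof of Theorem \ref{main}(b)]
Fix an integer $k>s$, take $q=2k$, and let $\nu$ be given by Proposition \ref{glue}. Choose an integer $K\ge2/\nu$ with $2K^{-s}\le\nu$, and put $N_n=K^n$. Then $N_n^*\le2N_n$.

Choose a rate $\tilde\omega$ with $\tilde\omega/\omega\to\infty$ that still satisfies the integral condition. Let $t_n=\inf\{t\ge1:\tilde\omega(t)>N_n\}$. Since $N_n$ is geometric,
\[
\sum_n\frac{N_n^{2s+1}}{t_n}=\int_1^\infty\sum_{n:\,t_n<t}N_n^{2s+1}\,\frac{dt}{t^2}\lesssim\int_1^\infty\tilde\omega(t)^{2s+1}\frac{dt}{t^2}<\infty .
\]
Define
\[
\eta_n=\sum_l2^{-|n-l|}\big(8N_l^{2s+1}/t_l\big)^{1/2},\qquad\e_n=\eta_nN_n^{-s}.
\]
Then $(\eta_n)\in\ell^2$ and $1/2\le\eta_{n+1}/\eta_n\le2$. Consequently
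\[
\e_{n+1}\le\nu\e_n,\qquad2\le T_{n+1}/T_n\le4K^{2s+1},\qquad T_n<t_n,\qquad\log(N_n/\e_n)=O(n).
\]

Fix any background $U_0$. Proposition \ref{glue} gives
\[
2^{js}\|\Delta_j(U_n-U_{n-1})\|_{L^2}\lesssim\eta_n\min\big\{(2^j/N_n)^s,\,(N_n/2^j)^{k-s}\big\}.
\]
By Schur's test, $U_n$ converges in $H^s$ to a limit $u_0$ with
\[
\|u_0-U_0\|_{H^s}^2\lesssim\sum_{n\ge n_0}\eta_n^2 .
\]
The right side tends to $0$ as $n_0\to\infty$, and the backgrounds are dense by (F3). So the data obtained in this way are dense in $H^s_+$.

For large $|t|$, and $n$ as in \eqref{window}, we have $\e_n^2T_{n-2}\gtrsim N_n$. Hence \eqref{lower} yields
\[
\log\|u(t)\|_{H^r}\gtrsim N_n\ge\tilde\omega(T_n)\ge\tilde\omega(|t|).
\]
This proves \eqref{fast}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
The upper bound follows from Theorem \ref{main}(a), applied with an arbitrarily large Sobolev index. For the converse, take $q=2$ and
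\[
\e_n=e^{-n^2},\qquad N_n=\big\lceil e^{9n}\,\omega(\e_{n+2}^{-3})\big\rceil .
\]
The hypothesis on $\omega$ gives $N_n\le N_n^*\le e^{o(n^2)}$. By \eqref{rough}, the series $\sum(U_n-U_{n-1})$ converges absolutely in every $H^k$, and its sum tends to $0$ in $C^\infty_+$ as $n_0\to\infty$. So the limits $u_0$ are smooth and form a dense set.

For large $n$ we have $T_n\le\e_n^{-3}$. If $t$ satisfies \eqref{window}, then
\[
\e_n^2T_{n-2}\ge e^{-8n+8}N_{n-2}\ge e^{n-10}\omega(\e_n^{-3})\ge e^{n-10}\omega(|t|).
\]
Since $\log(N_n/\e_n)=O(n^2)$, \eqref{lower} gives \eqref{fast} for every $r>1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Write $\alpha=1/(2\sigma+1)$, so that $\sigma>s$. Repeat the construction in the proof of Theorem \ref{main}(b), with the same $N_n$ and with $\e_n=N_n^{-\sigma}$. Since $(\e_nN_n^s)\in\ell^2$, convergence and density follow as before. Now $T_n=2\pi N_n^{1/\alpha}$, and \eqref{lower} gives $\log\|u(t)\|_{H^r}\gtrsim|t|^\alpha$ for large $|t|$.

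In the other direction, $\rank H_{U_n}=O(N_n)$ and $\|H_{u_0-U_n}\|\le\|u_0-U_n\|_{L^\infty}\lesssim\e_n$. Hence $\mu_j(u_0)\lesssim j^{-\sigma}$. Proposition \ref{upper}, applied to the sequence $(C2^{-k\sigma})_k$, gives $\log\|u(t)\|_{H^s}\lesssim|t|^\alpha$.

(b) Choose $t_k\uparrow\infty$ with $\sum_k\omega(t_k)^{2s+1}/t_k<\infty$. The rate
\[
\tilde\omega(t)=\Big(1+\sum_{t_k\le t}\omega(t_k)^{2s+1}\Big)^{1/(2s+1)}
\]
satisfies the integral condition, and $\tilde\omega(t_k)\ge\omega(t_k)$. The sets
\[
\{u_0\in H^s_+:\ \|u(t)\|_{H^r}>e^{n\omega(t)}\text{ for some }t\ge n\}
\]
are open by (F1), and dense by Theorem \ref{main}(b) applied to $\tilde\omega$. Intersect them over $n\ge1$ and over a sequence of indices $r$ decreasing to $1/2$. Baire's theorem finishes the proof.
\end{proof}

\end{document}
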